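\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,linktocpage=true]{hyperref}

\title{Non-vanishing of Hochschild Cohomology for Nuclear C$^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Cs}{C$^*$}
\newcommand{\IN}{\mathbb N}
\newcommand{\CC}{\mathbb C}
\newcommand{\MM}{\mathbb M}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Lim}{\operatorname*{Lim}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
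\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that the Hochschild cohomology of a separable nuclear \Cs-algebra with coefficients in itself can be non-zero in every degree $n\geq2$, in both the bounded and the completely bounded theory. This happens for a unital AF-algebra whose irreducible representations are all finite dimensional. It also happens for every separable \Cs-algebra with uncountably many antiliminal primitive quotients, such as $C([0,1])\otimes B$ for any separable $B$ not of type I, and the \Cs-algebra of the discrete Heisenberg group. In all these cases the cohomology groups are not Hausdorff. Finally, we prove that our AF-algebra is not stable, in the sense of Johnson, under small perturbations of its multiplication.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

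The continuous Hochschild cohomology of operator algebras goes back to the work of Johnson, Kadison and Ringrose in the early 1970's \cite{j72,jkr,kr}. The groups $H^n(A,A)$, with coefficients in the algebra itself, have always been at the centre of the theory. The first one measures outer derivations, and the next two govern perturbations. Indeed, Johnson \cite{j77} and Raeburn and Taylor \cite{rt} proved that a Banach algebra with $H^2(A,A)=H^3(A,A)=0$ is \emph{stable under perturbations}: every associative product close to the given one is carried to it by a linear isomorphism close to the identity.

For von Neumann algebras the Kadison--Ringrose conjecture predicts that all these groups vanish. Christensen and Sinclair proved this for the completely bounded groups $H^n_\cb$ (see \cite[Chapter 4]{ss}), and a proof of the conjecture itself has recently been given in \cite{oai}. For separable \Cs-algebras, degree one is completely understood through the work of Elliott \cite{ell} and of Akemann and Pedersen \cite{ap}. Much less is known in higher degrees, even for nuclear algebras. These are amenable by Haagerup's theorem \cite{haa}, so their cohomology vanishes with coefficients in any dual module, but $A$ itself is rarely such a module. Johnson \cite{j77} showed that $H^2(A,A)$ and $H^3(A,A)$ vanish when $A$ is separable, unital and commutative. Phillips and Raeburn \cite{pr} characterized separable unital continuous trace algebras by the vanishing of a related theory, central cohomology.

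It has remained open, as far as we know, whether $H^n(A,A)=0$ for every separable nuclear \Cs-algebra $A$ and every $n\geq2$, and whether all such algebras are stable under perturbations. The missing vanishing theorem is pointed out by Ricard and Roydor \cite{rr}. They prove a noncommutative Amir--Cambern theorem by cohomological means for von Neumann algebras, but have to rely on the isomorphism theorem of \cite{cssww} in the separable nuclear case. The corresponding question for uniform Roe algebras is raised in \cite{lw}. The closest negative results are the examples of Choi and Christensen \cite{cc}, which are not separable, and Johnson's example \cite{j82}, which concerns two subalgebras of $B(H)$ at small Kadison--Kastler distance rather than two products on one Banach space.

The aim of this paper is to answer both questions in the negative. We isolate a property of the spectrum, which we call \emph{infinite depth}. Our main result, Theorem \ref{thm:main}, states that \emph{if $A$ is a separable \Cs-algebra of infinite depth, then $H^n(A,A)$ and $H^n_\cb(A,A)$ are non-zero, and not even Hausdorff, for every $n\geq2$}. The property is a common one. It holds for a unital AF-algebra with only finite dimensional irreducible representations. It also holds whenever there are uncountably many primitive ideals with antiliminal quotient. Thus the theorem covers $C([0,1])\otimes B$ when $B$ is the CAR algebra, a Cuntz algebra or the Jiang--Su algebra, as well as the full \Cs-algebras of the discrete Heisenberg group and of the countable non-abelian free groups. In Theorem \ref{thm:unstable} we show that the AF-algebra just mentioned is not stable under perturbations.

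The obstruction is finite dimensional. We consider cochains on a tensor product of matrix algebras that preserve every initial segment of the product, and we prove that primitives of this kind cannot be uniformly bounded. In degree two this reflects the logarithmic growth of the triangular truncation of the Hilbert matrix (cf.\ \cite{kp}). A stopping time argument then shows that a uniform bound in degree $n+1$ would give one in degree $n$. To place these cochains inside a \Cs-algebra we use summable central sequences, as is done for derivations in \cite{ap}. We construct them by a method of Kishimoto, Ozawa and Sakai \cite{kos}.

\subsection*{Outline of the paper}
In \textbf{Section 2} we recall the Hochschild complex, introduce adapted cochains on filtered matrix algebras, and explain how to cut an adapted cocycle in two.

\textbf{Section 3} contains the finite dimensional part of the argument, which shows that there is no uniform bound for adapted primitives in any degree.

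In \textbf{Section 4} we define infinite depth and transfer cochains in both directions between matrix algebras and a \Cs-algebra with this property. This leads to the main theorem.

\textbf{Section 5} collects the examples, and \textbf{Section 6} deals with perturbations of the multiplication.

\subsection*{Notation}
Ideals are closed and two-sided, and c.p.c.\ stands for completely positive and contractive. We also use the following symbols.
\begin{enumerate}[leftmargin=5em,labelsep=1em]
\item[$\MM_m$] The algebra of complex $m\times m$ matrices.
\item[$\tau$] The tracial state of a matrix algebra.
\item[$\tilde A$] The \Cs-algebra obtained by adjoining a new unit to $A$, even if $A$ is unital.
\item[$\mathcal M(I)$] The multiplier algebra of an ideal $I$ of $A$, regarded inside $I^{**}\subset\tilde A^{**}$.
\item[$f|_B$] The restriction of a multilinear map $f$ to arguments from $B$.
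\item[$\Lim_y$] For $y\in\IN^N$, the iterated limit $\lim_{y_1}\cdots\lim_{y_N}$ along a fixed free ultrafilter on $\IN$. It is itself a limit along an ultrafilter on $\IN^N$.
\end{enumerate}

\section{Definitions and Properties}

Let $A$ be a \Cs-algebra and $V$ a Banach $A$-bimodule. We write $C^n(A,V)$ for the space of bounded $n$-linear maps $A^n\to V$, with $C^0(A,V)=V$. The coboundary is
\begin{align*}
\partial f(a_1,\dots,a_{n+1})={}&a_1f(a_2,\dots,a_{n+1})+\sum_{r=1}^n(-1)^rf(a_1,\dots,a_ra_{r+1},\dots,a_{n+1})\\
&+(-1)^{n+1}f(a_1,\dots,a_n)a_{n+1},
\end{align*}
so that $\partial x(a)=ax-xa$ in degree zero. If $\partial g=f$, we call $g$ a \emph{primitive} of $f$. The cohomology of this complex is $H^n(A,V)$. The cup product of cochains of degrees $n$ and $m$ is
\[
(f\cup g)(a_1,\dots,a_{n+m})=f(a_1,\dots,a_n)\,g(a_{n+1},\dots,a_{n+m}),
\]
and $\partial(f\cup g)=\partial f\cup g+(-1)^nf\cup\partial g$. For an algebra $B$, the ampliation $\id_B\otimes f$ is given by
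\[
(\id_B\otimes f)(b_1\otimes a_1,\dots,b_n\otimes a_n)=b_1\cdots b_n\otimes f(a_1,\dots,a_n).
\]
Ampliation commutes with $\partial$. We put $f^{(l)}=\id_{\MM_l}\otimes f$ and $\norm f_\cb=\sup_l\norm{f^{(l)}}$. The cochains with $\norm f_\cb<\infty$ form the complex $C^\bullet_\cb(A,A)$, whose cohomology is $H^\bullet_\cb(A,A)$. A cochain on a unital algebra is \emph{normalized} if it vanishes whenever one of its arguments is $1$.

\subsection{Adapted cochains}
A \emph{filtered matrix algebra} is an ordered tensor product $M=L_1\otimes\dots\otimes L_N$ of full matrix algebras. We regard
\[
M_{\leq j}=L_1\otimes\dots\otimes L_j\qquad\text{and}\qquad M_{>j}=L_{j+1}\otimes\dots\otimes L_N
\]
as unital subalgebras of $M$. A \emph{block} is the product of a set of consecutive factors. The empty product $\CC$ is allowed.

\begin{definition}
For $n\geq1$, a cochain $f\in C^n(M,M)$ is \emph{adapted} if it preserves each $M_{\leq j}$, that is, $f(M_{\leq j},\dots,M_{\leq j})\subset M_{\leq j}$ for $1\leq j\leq N$. We denote by $C^n_\ad(M)$ the space of normalized adapted $n$-cochains.
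\end{definition}

These spaces are preserved by $\partial$ and by cup products. If $f$ is a cochain on a block $B$ of $M$, we write $\hat f=\id\otimes f\otimes\id$ for its \emph{extension} to $M$. It has the same cb-norm as $f$, and $f\in C^n_\ad(B)$ implies $\hat f\in C^n_\ad(M)$.

\begin{definition}
Let $n\geq2$. For cocycles $f,f'\in C^n_\ad(M)$ we write $f\sim_Rf'$ if $f-f'$ has a primitive $g\in C^{n-1}_\ad(M)$ with $\norm g_\cb\leq R$. We let $\Gamma_n$ be the least $R$ such that $f\sim_R0$ for every filtered matrix algebra $M$ and every cocycle $f\in C^n_\ad(M)$ with $\norm f_\cb\leq1$. If there is no such $R$, we set $\Gamma_n=\infty$.
\end{definition}

The classical normalization procedure respects adaptedness, as we now record.

\begin{lemma}\label{lem:normalize}
Let $n\geq2$, and let $g\in C^{n-1}(M,M)$ be adapted with $\partial g$ normalized. Then there is $g'\in C^{n-1}_\ad(M)$ with $\partial g'=\partial g$ and $\norm{g'}_\cb\leq(n+1)^{n-1}\norm g_\cb$.
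\end{lemma}
\begin{proof}
For $n=2$ we have $g(1)=\partial g(1,1)=0$, so assume $n\geq3$. Suppose that $g$ vanishes when one of its first $r-1$ arguments is $1$. Let $\chi$ be the $(n-2)$-cochain obtained by fixing the $r$-th argument of $g$ to be $1$. Then $\partial\chi$ vanishes when one of its first $r-1$ arguments is $1$. The identity $\partial g(a_1,\dots,a_{r-1},1,1,a_{r+1},\dots,a_{n-1})=0$ shows that $g+(-1)^r\partial\chi$ vanishes when its $r$-th argument is $1$. This cochain is adapted and has cb-norm at most $(n+1)\norm g_\cb$. Apply this step for $r=1,\dots,n-1$.
\end{proof}

\subsection{Factorization}
A \emph{string} over $M$ is a tuple $\xi=(\xi_1,\dots,\xi_n)$ of contractions $\xi_r\in M\otimes B(K_r,K_{r-1})$, where the $K_r$ are Hilbert spaces and $K_0=K_n=\CC$. Letting $a\in M$ act as $a\otimes1$, we put $\partial\xi_r(a)=a\xi_r-\xi_ra$ and
\[
[\xi]=\partial\xi_1\cup\dots\cup\partial\xi_n .
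\]
This is a normalized cocycle in $C^n(M,M)$ of cb-norm at most $2^n$.

\begin{lemma}\label{lem:factor}
Let $n\geq2$. Every normalized cocycle $f\in C^n(M,M)$ with $\norm f_\cb\leq1$ is of the form $[\xi]$ for a string $\xi$.
\end{lemma}
\begin{proof}
Let $(e_{ij})$ be matrix units for $M$. The cochain
\[
g(a_1,\dots,a_{n-1})=\sum_ie_{i1}f(e_{1i},a_1,\dots,a_{n-1})
\]
is a primitive of $f$ with $\norm g_\cb\leq1$. Every unital representation of $M$ is a multiple of the identity representation. Hence the Christensen--Sinclair representation theorem \cite{cs} gives a string $\xi$ with $g(a_1,\dots,a_{n-1})=\xi_1a_1\xi_2\cdots a_{n-1}\xi_n$.

To see that $\partial g=[\xi]$, identify $M^{\otimes(m+1)}$ with $C^m(M,M)$ by letting $x_0\otimes\dots\otimes x_m$ act as $x_0a_1x_1\cdots a_mx_m$. Then $\partial$ is the alternating sum of the insertions of a factor $1$. Let $Q:M^{\otimes(n+1)}\to M\otimes(M/\CC1)^{\otimes n}$ be the quotient map. One has
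\[
Q(x_0\cup\partial x_1\cup\dots\cup\partial x_n)=Q(x_0\otimes x_1\otimes\dots\otimes x_n).
\]
Thus $Q$ is surjective on the normalized cochains, and therefore injective on them by a dimension count. By linearity the same formula gives $Q([\xi])=Q(1\otimes g)=Q(\partial g)$.
\end{proof}

\subsection{Cutting a cocycle}
Fix $0\leq k\leq N$ and a state $\omega$ on $P=M_{\leq k}$. We denote by $E$ the slice map $\omega\otimes\id$ from $M\otimes B(K',K)$ onto $M_{>k}\otimes B(K',K)$. If $\xi$ is a string over $M$, then $E\xi=(E\xi_1,\dots,E\xi_n)$ is a string over $M_{>k}$. The next lemma is a version of the usual reduction of a cocycle relative to a subalgebra (cf.\ \cite[Chapter 3]{ss}).

\begin{lemma}\label{lem:cut}
Let $n\geq2$, and suppose that $f=[\xi]$ is adapted. Then $f'=[E\xi]$ belongs to $C^n_\ad(M_{>k})$, and $f\sim_R\widehat{f|_P}+\widehat{f'}$ with $R=(n+1)2^n$.
\end{lemma}
\begin{proof}
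Choose matrix units $(e_{il})$ for $P$ in which the density of $\omega$ is diagonal, with entries $\lambda_l$. Let $x_\gamma$ run over the elements $\lambda_l^{1/2}e_{il}$. Then $E=\sum_\gamma x_\gamma(\,\cdot\,)x_\gamma^*$ and $\sum_\gamma x_\gamma x_\gamma^*=1$, so
\[
\xi_r-E\xi_r=\sum_\gamma x_\gamma\,\partial\xi_r(x_\gamma^*).
\]
Consider the following normalized cochains on $M$:
\begin{align*}
f_r&=\partial E\xi_1\cup\dots\cup\partial E\xi_r\cup\partial\xi_{r+1}\cup\dots\cup\partial\xi_n,\\
g_r&=\partial E\xi_1\cup\dots\cup\partial E\xi_{r-1}\cup(\xi_r-E\xi_r)\cup\partial\xi_{r+1}\cup\dots\cup\partial\xi_n .
\end{align*}
We have $f_0=f$, $f_n=\widehat{f'}$, $\norm{g_r}_\cb\leq2^n$ and $f_{r-1}-f_r=(-1)^{r-1}\partial g_r$. Since each $E\xi_r$ commutes with $P$,
\begin{align*}
g_1(a_1,\dots,a_{n-1})&=\sum_\gamma x_\gamma f(x_\gamma^*,a_1,\dots,a_{n-1}),\\
g_r(a_1,\dots,a_{n-1})&=\sum_\gamma f_{r-1}(a_1,\dots,a_{r-1}x_\gamma,x_\gamma^*,a_r,\dots,a_{n-1})\qquad(r\geq2).
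\end{align*}
By induction on $r$, all the $g_r$ and $f_r$ preserve $M_{\leq j}$ for $j\geq k$. In particular, $f'$ is adapted.

For $r\geq2$ the cochain $g_r$ vanishes on $P$, so it is adapted. For the same reason $g_1-\widehat{g_1|_P}$ is adapted. As $f_1$ vanishes on $P$, we have $\partial(g_1|_P)=f|_P$. Therefore
\[
f-\widehat{f|_P}-\widehat{f'}=\partial\Big(g_1-\widehat{g_1|_P}+\sum_{r=2}^n(-1)^{r-1}g_r\Big).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:last}
Let $n\geq2$ and $N\geq1$, and let $f\in C^n_\ad(M)$ be a cocycle. Then $f\sim_R\widehat{f|_P}$, where $P=M_{\leq N-1}$ and $R=(n+2)2^n\norm f_\cb$. Consequently $f$ has a primitive in $C^{n-1}_\ad(M)$.
\end{corollary}
\begin{proof}
By scaling and Lemma \ref{lem:factor} we may assume that $\norm f_\cb=1$ and $f=[\xi]$. Apply Lemma \ref{lem:cut} with $k=N-1$. The cocycle $[E\xi]$ lives on the single factor $L_N$, so its primitive $E\xi_1\cup\partial E\xi_2\cup\dots\cup\partial E\xi_n$ is adapted. The last assertion follows by induction on $N$.
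\end{proof}

\section{The Size of Adapted Primitives}

In this section we prove that $\Gamma_n=\infty$ for all $n\geq2$. We first split an adapted cocycle into $p$ consecutive pieces of size $O(1/p)$. We then show that a finite value of $\Gamma_{n+1}$ would allow us to reassemble the pieces with a gain of a factor $\log p$.

\subsection{Decomposition into small pieces}
For a string $\xi$ put
\[
e(\xi)=\norm{\xi_1\xi_1^*+\xi_n^*\xi_n}\in[0,2].
\]
Both summands belong to $M$, because $K_0=K_n=\CC$.

\begin{lemma}\label{lem:energy}
Let $n\geq2$, suppose that $f=[\xi]$ is adapted, and let $P=M_{\leq k}$. If $\norm{f|_P}_\cb>t$, then the state $\omega$ on $P$ can be chosen so that $e(E\xi)<e(\xi)-2^{-n-1}t$.
\end{lemma}
\begin{proof}
Write $P=B(H)$ and $M_{>k}=B(H')$. There are contractions $a_1,\dots,a_n\in\MM_l\otimes P$ and unit vectors $\zeta,\zeta'\in\CC^l\otimes H$ such that
\[
t':=|\ip{(f|_P)^{(l)}(a_1,\dots,a_n)\zeta,\zeta'}|>t .
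\]
Choose a state $\omega$ on $P$ such that $4\omega$ dominates each of the vector functionals of $\zeta$, $a_n\zeta$, $\zeta'$ and $a_1^*\zeta'$. Put $\eta_r=\xi_r-E\xi_r$, and consider the positive elements $d_1=E(\eta_1\eta_1^*)$ and $d_n=E(\eta_n^*\eta_n)$ of $M_{>k}$.

Let $v\in H'$ be any unit vector. We suppress ampliations by $\MM_l$. By the choice of $\omega$, both $\norm{\eta_n(\zeta\otimes v)}^2$ and $\norm{\eta_n(a_n\zeta\otimes v)}^2$ are at most $4\ip{d_nv,v}$. Since $\partial\xi_n(a_n)=a_n\eta_n-\eta_na_n$, this gives the first of the estimates
\[
\norm{\partial\xi_n(a_n)(\zeta\otimes v)}\leq4\ip{d_nv,v}^{1/2},\qquad
\norm{\partial\xi_1(a_1)^*(\zeta'\otimes v)}\leq4\ip{d_1v,v}^{1/2},
\]
and the second is obtained in the same way. As $f$ preserves $P$,
\begin{align*}
t'&=|\ip{\partial\xi_1(a_1)\cdots\partial\xi_n(a_n)(\zeta\otimes v),\zeta'\otimes v}|\\
&\leq2^{n+2}\ip{d_1v,v}^{1/2}\ip{d_nv,v}^{1/2}\leq2^{n+1}\ip{(d_1+d_n)v,v}.
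\end{align*}
The vector $v$ was arbitrary, so $d_1+d_n\geq2^{-n-1}t'$. Hence
\[
(E\xi_1)(E\xi_1)^*+(E\xi_n)^*(E\xi_n)=E(\xi_1\xi_1^*+\xi_n^*\xi_n)-d_1-d_n\leq e(\xi)-2^{-n-1}t'.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:pieces}
For $n\geq2$ and $p\geq1$ there is a constant $R=R(n,p)$ with the following property. If $f\in C^n_\ad(M)$ is a cocycle with $\norm f_\cb\leq1$, then there are a decomposition $M=B_1\otimes\dots\otimes B_p$ into consecutive blocks and cocycles $f_c\in C^n_\ad(B_c)$ such that
\[
\norm{f_c}_\cb\leq\frac{2^{n+2}}p\qquad\text{and}\qquad f\sim_R\sum_{c=1}^p\hat f_c .
\]
\end{proposition}
\begin{proof}
Put $t=2^{n+2}/p$ and write $f=[\xi]$. If $\norm f_\cb\leq t$, we take all of $M$ as one block and stop. Otherwise let $k$ be least such that the restriction of $f$ to $M_{\leq k}$ has cb-norm greater than $t$, and choose $\omega$ by Lemma \ref{lem:energy}. Let $B_1=M_{\leq k}$. Restrict $f$ to $M_{\leq k-1}$, and let $f_1$ be the extension of this restriction to $B_1$. Then $\norm{f_1}_\cb\leq t$. By Lemma \ref{lem:cut}, followed by Corollary \ref{cor:last} applied on $B_1$,
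\[
f\sim_{R_0}\hat f_1+\widehat{[E\xi]} .
\]
Here $R_0$ depends only on $n$, since every string gives a cocycle of cb-norm at most $2^n$.

Now repeat the procedure with the string $E\xi$ over $M_{>k}$. Each cut lowers $e$ by more than $2/p$, so there are fewer than $p$ cuts. We add empty blocks if necessary and take $R=pR_0$.
\end{proof}

\subsection{The Hilbert matrix}
Write $\ell_p=1+\frac12+\dots+\frac1p$. Let $h(m)=1/m$ for integers $m$ with $0<|m|\leq p$, and $h(m)=0$ otherwise. The partial sums of $\sum_m\sin(mt)/m$ are uniformly bounded. Hence convolution by $h$ on $\ell^2(\mathbb Z)$ has norm at most an absolute constant $\kappa$, independent of $p$.

\begin{proposition}\label{prop:hilbert}
Let $n\geq1$ and suppose that $\Gamma:=\Gamma_{n+1}<\infty$. Let $M=B_1\otimes\dots\otimes B_p$ be a decomposition into consecutive blocks, and let $f_c\in C^n_\ad(B_c)$ be cocycles with $\norm{f_c}_\cb\leq1$. Then there is a cocycle $f'\in C^n_\ad(M)$ with
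\[
\norm{f'}_\cb\leq4\kappa\Gamma\,p/\ell_p
\]
such that $\sum_c\hat f_c=f'$ if $n=1$, and $\sum_c\hat f_c\sim_Rf'$ with $R=12n\kappa\Gamma p^2$ if $n\geq2$.
\end{proposition}
\begin{proof}
Take copies $Z_d$ of $\MM_2$ for $-p<d\leq2p$, and form the filtered matrix algebra
\[
M^+=Z_{1-p}\otimes\dots\otimes Z_0\otimes B_1\otimes Z_1\otimes B_2\otimes Z_2\otimes\dots\otimes B_p\otimes Z_p\otimes\dots\otimes Z_{2p}.
\]
Thus $B_c$ precedes $Z_d$ exactly when $c\leq d$. We regard $M$ as a subalgebra of $M^+$. Let $z_d\in Z_d$ be a rank one projection, so that $\norm{\partial z_d}_\cb\leq1$. The cocycle
\[
\Phi=\sum_{d,c}h(c-d)\,\partial z_d\cup\hat f_c\in C^{n+1}_\ad(M^+)
\]
is the product of a row of length $3p$, a scalar matrix of norm at most $\kappa$, and a column of length $p$. So $\norm\Phi_\cb\leq2\kappa p$. Choose a primitive $\Psi\in C^n_\ad(M^+)$ of $\Phi$ with $\norm\Psi_\cb\leq2\kappa\Gamma p$.

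For $-p\leq d\leq2p$, let $S_d:M^+\to M$ be the slice map of the product state on $\bigotimes_iZ_i$ which sends $z_i$ to $1$ for $i\leq d$ and to $0$ for $i>d$. It is an $M$-bimodule map, and $\Phi$ vanishes on $M$. Hence
\[
\Psi_d=S_d\circ\Psi|_M
\]
is a cocycle in $C^n_\ad(M)$.

Fix $d>-p$. To compare $\Psi_d$ with $\Psi_{d-1}$, let $u\in Z_d$ be a self-adjoint unitary with $uz_du=1-z_d$. Then $S_d(x)=S_{d-1}(uxu)$. For $F\in C^m(M^+,M^+)$ define $\iota F\in C^{m-1}(M,M^+)$ by
\[
\iota F(b_1,\dots,b_{m-1})=\sum_{r=0}^{m-1}(-1)^rF(b_1,\dots,b_r,u,b_{r+1},\dots,b_{m-1}).
\]
Since $u$ commutes with $M$, we have on $M$ the standard homotopy formula
\begin{equation}\label{eq:cartan}
u\Psi-\Psi u=\iota\partial\Psi+\partial\iota\Psi .
\end{equation}
Indeed, the terms of $\iota\partial\Psi$ containing $b_ru$ and $ub_r$ cancel in pairs, its two extreme terms give the left-hand side, and the remaining terms cancel against $\partial\iota\Psi$. Each $\partial z_i$ vanishes on $M$, so
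\[
\iota\partial\Psi=\iota\Phi=(uz_d-z_du)\sum_ch(c-d)\hat f_c .
\]
Now apply the $M$-bimodule map $x\mapsto S_{d-1}(xu)$ to \eqref{eq:cartan}. Since $(uz_d-z_du)u=1-2z_d$ and $S_{d-1}(z_d)=0$, we obtain
\begin{equation}\label{eq:step}
\Psi_d-\Psi_{d-1}=\sum_ch(c-d)\hat f_c+\partial\chi_d,\qquad\text{where }\chi_d=S_{d-1}(\iota\Psi(\,\cdot\,)u).
\end{equation}
Note that $\norm{\chi_d}_\cb\leq n\norm\Psi_\cb$.

Let $P=\bigotimes_{c\leq d}B_c$. Adaptedness of $\Psi$ has two consequences. First, $\chi_d$ preserves every $M_{\leq j}$ which contains $P$. For $n=1$ this means that $\chi_d\in P$. Second, the values of $\Psi|_P$ involve only factors preceding $Z_d$, so $\Psi_d$ and $\Psi_{d-1}$ agree on $P$. Moreover, $\hat f_c$ vanishes on $P$ for $c>d$. Restrict \eqref{eq:step} to $P$, extend the resulting identity to $M$, and subtract it from \eqref{eq:step}. This gives
\begin{equation}\label{eq:truncated}
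\Psi_d-\Psi_{d-1}=\sum_{c>d}h(c-d)\hat f_c+\partial\chi'_d,\qquad\text{where }\chi_d'=\chi_d-\widehat{\chi_d|_P}.
\end{equation}
If $n=1$, then $\chi'_d=0$. If $n\geq2$, then $\chi'_d$ is normalized, vanishes on $P$ and preserves every larger $M_{\leq j}$, so it belongs to $C^{n-1}_\ad(M)$.

For each $c\in\{1,\dots,p\}$ we have $\sum_{-p<d<c}h(c-d)=\ell_p$. Summing \eqref{eq:truncated} over the $3p$ values of $d$ therefore yields
\[
\Psi_{2p}-\Psi_{-p}=\ell_p\sum_c\hat f_c+\partial\sum_d\chi'_d .
\]
Thus $f'=(\Psi_{2p}-\Psi_{-p})/\ell_p$ is as required.
\end{proof}

\begin{theorem}\label{thm:gamma}
$\Gamma_n=\infty$ for every $n\geq2$.
\end{theorem}
\begin{proof}
Suppose that $\Gamma_2<\infty$. Apply Proposition \ref{prop:hilbert} with $n=1$, $B_c=\MM_2$ and $f_c=\partial w_c$, where $w_c\in B_c$ is a rank one projection. The element $\sum_cw_c$ has eigenvalues $0$ and $p$, so $\sum_c\hat f_c=\partial(\sum_cw_c)$ has norm at least $p$. It follows that $\ell_p\leq4\kappa\Gamma_2$ for all $p$, which is absurd.

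It remains to show that $\Gamma_{n+1}<\infty$ implies $\Gamma_n<\infty$ when $n\geq2$. Fix $p$ so large that $2^{n+4}\kappa\Gamma_{n+1}/\ell_p\leq\frac12$. Let $f\in C^n_\ad(M)$ be a cocycle with $\norm f_\cb\leq1$. Decompose it by Proposition \ref{prop:pieces}, and apply Proposition \ref{prop:hilbert} to the rescaled pieces. We obtain a cocycle $f'\in C^n_\ad(M)$ with $\norm{f'}_\cb\leq\frac12$ and $f\sim_Rf'$, where $R$ depends on neither $M$ nor $f$. Iterating this and summing a geometric series gives $f\sim_{2R}0$.
\end{proof}

\section{The Non-vanishing Theorem}

Throughout this section $A$ is a separable \Cs-algebra. Let $\pi$ be an irreducible representation of $A$ and $Y$ a set of irreducible representations. We write $\pi\prec Y$ if, for every unit vector $\zeta\in H_\pi$ and every $m$, there are $\pi_k\in Y$ and isometries $v_k:\CC^m\to H_{\pi_k}$ such that
\begin{equation}\label{eq:prec}
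v_k^*\pi_k(a)v_k\longrightarrow\ip{\pi(a)\zeta,\zeta}1_m\qquad\text{for all }a\in A .
\end{equation}
In other words, $\pi$ is a limit of members of $Y$ with arbitrarily large multiplicity.

\begin{definition}\label{def:depth}
The algebra $A$ has \emph{infinite depth} if, for every $N$, there are non-empty sets $Y_0,\dots,Y_N$ of irreducible representations of $A$ such that, for $1\leq j\leq N$,
\begin{enumerate}[(a)]
\item $\pi\prec Y_j$ for every $\pi\in Y_{j-1}$;
\item no member of $Y_j$ vanishes on the ideal $I_j=\bigcap_{\pi\in Y_{j-1}}\ker\pi$.
\end{enumerate}
\end{definition}

Condition (a) implies that $I_1\supset I_2\supset\dots\supset I_N$.

\subsection{Central sequences}
We use the following result of Kishimoto, Ozawa and Sakai \cite[Property 1.3 and Section 4]{kos}, which rests on \cite{haa} and holds for every \Cs-algebra. Given a pure state $\omega$ of $A$, a finite set $F\subset A$ and $\eps>0$, there are finitely many $x_i\in A$ such that
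\begin{equation}\label{eq:kos}
\sum_ix_ix_i^*\leq1,\qquad\sum_i\omega(x_ix_i^*)=1,\qquad\Big\lVert\Big[a,\sum_ix_ibx_i^*\Big]\Big\rVert\leq\eps\norm b
\end{equation}
for all $a\in F$ and $b\in A$. The next lemma is a matrix version of the argument in \cite[Section 3]{kos}.

\begin{lemma}\label{lem:central}
Let $\pi\prec Y$, let $\omega$ be a vector state of $\pi$, and let $I$ be an ideal on which no member of $Y$ vanishes. Given $m$, a finite set $F\subset A$ and $\eps>0$, there are $\pi'\in Y$, an isometry $v:\CC^m\to H_{\pi'}$ and a c.p.c.\ map $\sigma:\MM_m\to I$ such that
\[
\norm{v^*\pi'(a)v-\omega(a)1_m}\leq\eps,\qquad\norm{[a,\sigma(x)]}\leq\eps,\qquad\norm{\pi'(\sigma(x))v-vx}\leq\eps
\]
for all $a\in F$ and all contractions $x\in\MM_m$.
\end{lemma}
\begin{proof}
Take $(x_i)$ as in \eqref{eq:kos} and $(\pi_k,v_k)$ as in \eqref{eq:prec}. After multiplying the row $(x_i)$ by a scalar unitary matrix, we may assume that $\omega(x_ix_l^*)=\lambda_i\delta_{il}$. If $\lambda_i=0$, then $\pi_k(x_i^*)v_k\to0$. The vectors $\lambda_i^{-1/2}\pi_k(x_i^*)v_ke_r$, for $\lambda_i>0$ and $r\leq m$, are asymptotically orthonormal as $k\to\infty$. For large $k$ they are therefore within $o(1)$ of an orthonormal family $(\eta^k_{ir})$. Let $G_k$ be its span, and let $\beta_k:\MM_m\to B(G_k)$ be the $*$-homomorphism acting on the index $r$. Then
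\[
\beta_k(x)\pi_k(x_i^*)v_k-\pi_k(x_i^*)v_kx\longrightarrow0
\]
for all $i$ and $x$, where $\beta_k(x)$ is extended by zero on $G_k^\perp$.

The restriction of $\pi_k$ to $I$ is irreducible. By Kadison's transitivity theorem, $B(G_k)$ is a quotient of the \Cs-algebra of those $b\in I$ for which $G_k$ reduces $\pi_k(b)$. As the cone over $\MM_m$ is projective \cite{lor}, $\beta_k$ lifts to a c.p.c.\ (order zero) map $\beta_k'$ into this algebra. Put $\sigma_k(x)=\sum_ix_i\beta'_k(x)x_i^*$. It satisfies the commutator estimate by \eqref{eq:kos}, and
\[
\pi_k(\sigma_k(x))v_k=\pi_k\Big(\sum_ix_ix_i^*\Big)v_kx+o(1)=v_kx+o(1).
\]
Any sufficiently large $k$ will do.
\end{proof}

From now on we assume that $A$ has infinite depth. Given a filtered matrix algebra $M=L_1\otimes\dots\otimes L_N$, with $L_j=\MM_{m_j}$, we fix $Y_j$ and $I_j$ as in Definition \ref{def:depth}. Below, $\IN^0$ is a single point, and $y\to\infty$ means that $y$ leaves every finite set.

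\begin{proposition}\label{prop:tree}
There are states $\omega_y$ of $\tilde A$, for $y\in\IN^j$ and $0\leq j\leq N$, and c.p.c.\ maps $\rho_y:L_j\to I_j$, for $y\in\IN^j$ and $1\leq j\leq N$, with the following properties for $1\leq j\leq N$.
\begin{enumerate}[{\rm(i)}]
\item For $y\in\IN^{j-1}$, $\omega_{(y,k)}\to\omega_y$ weak$^*$ as $k\to\infty$.
\item For $a\in A$ and $x,x_1,\dots,x_r\in L_j$, as $y\to\infty$ in $\IN^j$,
\[
\norm{[a,\rho_y(x)]}\to0\quad\text{and}\quad\omega_y(\rho_y(x_1)\cdots\rho_y(x_r))\to\ip{x_1\cdots x_re_1,e_1}.
\]
\item The maps $\rho_y$, $y\in\IN^j$, have pairwise orthogonal ranges. The sum $\mu_j(x)=\sum_{y\in\IN^j}\rho_y(x)$ converges strictly in $\mathcal M(I_j)$, and $[a,\mu_j(x)]\in I_j$ for all $a\in A$.
\end{enumerate}
\end{proposition}
\begin{proof}
We proceed by induction on $j$, arranging that each $\omega_y$ with $y\in\IN^j$ is a vector state of a member of $Y_j$. For $j=0$ take any such state. For $j\geq1$, choose a quasicentral approximate unit $(u_l)$ of $I_j$ with $u_{l+1}u_l=u_l$, by taking convex combinations of functions of a strictly positive element \cite{arv}. Let $(F_t)$ be an increasing sequence of finite sets with dense union in $A$. Enumerate $\IN^j$ as $y(1),y(2),\dots$, and put $l_0'=0$.

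At step $t$ write $y=y(t)=(y',k)$. Choose $l_t>l'_{t-1}$ such that $\norm{[a,u_l]}\leq2^{-t}$ for all $l\geq l_t$ and $a\in F_t$. Apply Lemma \ref{lem:central} to $\omega_{y'}$, $Y_j$, $I_j$, $m_j$, $F_t\cup\{u_{l_t}\}$ and $2^{-t}$, obtaining $\pi'$, $v$ and $\sigma$. Since $\omega_{y'}$ vanishes on $I_j$, we have $\norm{\pi'(u_{l_t})v}^2\leq2^{-t}$. Choose $l'_t>l_t$ with $\norm{\pi'(u_{l'_t})v-v}\leq2^{-t}$, and set
\[
g_t=u_{l'_t}-u_{l_t},\qquad\rho_y=g_t\sigma(\,\cdot\,)g_t,\qquad\omega_y=\ip{\pi'(\,\cdot\,)ve_1,ve_1}.
\]
Then $|\omega_y(a)-\omega_{y'}(a)|\leq2^{-t}$ and $\norm{[a,\rho_y(x)]}\leq5\cdot2^{-t}\norm x$ for $a\in F_t$. Moreover, $\norm{\pi'(\rho_y(x))v-vx}\to0$ as $t\to\infty$. This gives (i) and (ii).

Since $g_tu_l=0$ for $l<l_t$, the $g_t$ are pairwise orthogonal and the sum in (iii) converges strictly. For $a\in\bigcup_tF_t$ the series $\sum_y[a,\rho_y(x)]$ converges in norm. So $[a,\mu_j(x)]\in I_j$ for these $a$, and then for all $a$ by density.
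\end{proof}

\subsection{From matrix algebras to $A$}
Let $s_j\in L_j\otimes L_j$ be a self-adjoint element such that $e^{is_j}$ is the flip unitary. Define unitaries in $\tilde A^{**}\otimes M$ by
\[
W_j=\exp\big(i(\mu_j\otimes\id)(s_j)\big)\in\tilde A^{**}\otimes L_j,\qquad W=W_1W_2\cdots W_N .
\]
We identify $a\in\tilde A$ with $a\otimes1$. For $g\in C^m(M,M)$ and $a_1,\dots,a_m\in\tilde A$ put
\begin{equation}\label{eq:T}
Tg(a_1,\dots,a_m)=(\id\otimes\tau)\big(W\,(\id\otimes g)(W^*a_1W,\dots,W^*a_mW)\,W^*\big).
\end{equation}
Then $\partial Tg=T\partial g$ and $\norm{Tg}_\cb\leq\norm g_\cb$, and $Tg$ is normalized when $g$ is. In general the values of $Tg$ lie only in the bidual. Adaptedness brings them back to $A$.

\begin{lemma}\label{lem:values}
If $m\geq1$ and $g\in C^m_\ad(M)$, then $Tg$ takes its values in $A$.
\end{lemma}
\begin{proof}
For $i\leq j$ we have $I_j\subset I_i$, so $W_i$ and $W_i^*$ multiply $I_j\otimes M$ into itself. By Proposition \ref{prop:tree}(iii),
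\begin{equation}\label{eq:essential}
W_j^*bW_j-b,\quad W_jbW_j^*-b\ \in\ I_j\otimes M_{\leq j}\qquad\text{for }b\in\tilde A\otimes M_{\leq j-1}.
\end{equation}
Let $U_j=W_1\cdots W_j$, with $U_0=1$. By \eqref{eq:essential} and induction, for $a\in\tilde A$ the element $U_j^*aU_j$ lies in $\tilde A\otimes M_{\leq j}$ and agrees with $U_{j-1}^*aU_{j-1}$ modulo $I_j\otimes M$. Set
\[
G_j=(\id\otimes g)(U_j^*a_1U_j,\dots,U_j^*a_mU_j).
\]
Then $G_j-G_{j-1}\in I_j\otimes M$. Since $g$ is normalized and adapted, $G_0=0$ and $G_{j-1}\in\tilde A\otimes M_{\leq j-1}$. Applying \eqref{eq:essential} to $G_{j-1}$, we get $W_jG_jW_j^*-G_{j-1}\in I_j\otimes M$. Hence
\[
WG_NW^*=\sum_{j=1}^NU_{j-1}(W_jG_jW_j^*-G_{j-1})U_{j-1}^*\in A\otimes M.\qedhere
\]
\end{proof}

Restricting to arguments in $A$, we have obtained a contractive map of complexes $T:C^\bullet_\ad(M)\to C^\bullet_\cb(A,A)$ in positive degrees.

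\subsection{From $A$ to matrix algebras}
We now recover an adapted primitive of $f$ from any bounded primitive of $Tf$. This takes two steps. In the first, a unital $*$-homomorphism $q:D\to M$ is used to regard $M$ as a $D$-bimodule, and $f\circ q$ denotes composition with $q$ in every variable.

\begin{lemma}\label{lem:back}
Let $n\geq2$ and $f\in C^n_\ad(M)$, and suppose that $Tf=\partial\psi$ with $\psi\in C^{n-1}(A,A)$. Then there are a \Cs-algebra $D$ generated by commuting unital subalgebras $D_1,\dots,D_N$, a unital $*$-homomorphism $q:D\to M$ with $q(D_j)=L_j$, and $\psi_1\in C^{n-1}(D,M)$ such that
\[
\partial\psi_1=f\circ q,\qquad\norm{\psi_1}\leq2^{n-1}\norm\psi,
\]
and $\psi_1$ maps $C^*(D_1,\dots,D_j)$ into $M_{\leq j}$ for every $j$.
\end{lemma}
\begin{proof}
Extend $\psi$ to a normalized cochain on $\tilde A$. This increases its norm by a factor of at most $2^{n-1}$. The identity $\partial\psi=Tf$ holds on $\tilde A$, as both sides are normalized.

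Let $\mathcal B$ be the norm ultrapower of $\tilde A^{**}$ over $\IN^N$ with respect to $\Lim_y$. Let $A_j\subset\mathcal B$ be the \Cs-algebra of classes of $\tilde A$-valued families which depend only on $y_1,\dots,y_j$. The cochains $\psi$ and $Tf$ act coordinatewise on $A_N$ and preserve each $A_j$. The families $y\mapsto\rho_{(y_1,\dots,y_j)}(x)$ define a c.p.c.\ map $\rho_j:L_j\to A_j$. Its range commutes with $A_{j-1}$ by Proposition \ref{prop:tree}(ii). Put $D_j=C^*(1,\rho_j(L_j))$ and $D=C^*(D_1,\dots,D_N)$.

Extend the states $\omega_y$ normally to $\tilde A^{**}$, and consider the state $\Omega((b_y))=\Lim_y\omega_y(b_y)$ of $\mathcal B$. By Proposition \ref{prop:tree}(i) and (ii),
\[
\Omega(\rho_j(x_1)\cdots\rho_j(x_r))=\ip{x_1\cdots x_re_1,e_1}.
\]
So the GNS representation of $\Omega|_{D_j}$ acts on $\CC^{m_j}$ and sends $\rho_j(x)$ to $x$. In particular $\Omega$ is pure on each $D_j$. As these algebras commute, $\Omega(d_1\cdots d_N)=\prod_j\Omega(d_j)$ for $d_j\in D_j$. Let $H_0$ be the subspace generated by $D$ from the cyclic vector in the GNS space of $\Omega$. It follows that $H_0$ can be identified with $\bigotimes_j\CC^{m_j}$, in such a way that $\rho_j(x)$ acts as $x\in L_j$.

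Let $\Theta:\mathcal B\to B(H_0)=M$ be the compression, and put $q=\Theta|_D$. Then $q$ is a $*$-homomorphism and $\Theta$ is a $D$-bimodule map. Since $A_j$ commutes with $D_l$ for $l>j$, we have $\Theta(A_j)\subset(M_{>j})'=M_{\leq j}$.

Regard $\mu_j(x)$ as a constant family in $\mathcal B$. By orthogonality, $\mu_j(x)\rho_j(1)=\rho_j(x)\rho_j(1)$. As $\rho_j(1)$ is the identity on $H_0$, the element $\mu_j(x)$ leaves $H_0$ invariant and acts on it as $x$. Thus $\Theta$ is multiplicative on the \Cs-algebra generated by $D$ and the $\mu_j(L_j)$, and $\Sigma=(\Theta\otimes\id)(W)$ is the flip unitary of $M\otimes M$. For $d_1,\dots,d_n\in D$, formula \eqref{eq:T} now gives
\begin{align*}
\Theta(Tf(d_1,\dots,d_n))&=(\id\otimes\tau)\big(\Sigma\,(\id\otimes f)(1\otimes q(d_1),\dots,1\otimes q(d_n))\,\Sigma\big)\\
&=f(q(d_1),\dots,q(d_n)).
\end{align*}
Therefore $\psi_1=\Theta\circ\psi|_D$ has all the stated properties.
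\end{proof}

The cochain $\psi_1$ need not factor through $q$, nor be completely bounded. Both defects are repaired at the cost of one large tensor factor, placed in the first position.

\begin{lemma}\label{lem:descent}
Let $n\geq2$, $l\geq1$ and $M'=L_2\otimes\dots\otimes L_N$, and suppose that $L_1\cong\MM_l\otimes M'$. Let $f\in C^n_\ad(M')$, and assume that $T\hat f=\partial\psi$ with $\psi\in C^{n-1}(A,A)$. Then $f$ has an adapted primitive $g$ on $M'$ with $\norm{g^{(l)}}\leq2^{n-1}\norm\psi$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:back} to $\hat f$, and write $m=n-1$ and $D'=C^*(D_2,\dots,D_N)$. A bounded multilinear map from a \Cs-algebra into a finite dimensional space has a separately weak$^*$ continuous extension to the bidual with the same norm \cite[Section 2]{jkr}. Extend $\psi_1$ and $q$ to $D^{**}$ in this way. By separate continuity, the conclusions of Lemma \ref{lem:back} persist for the weak$^*$ closures.

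The quotient $L_1$ of $D_1$ is a direct summand of $D_1^{**}$. So there is a $*$-homomorphism $\lambda:L_1\to D_1^{**}$ with $q\lambda=\id$. Its range commutes with $D'$. Composing $\psi_1$ with the $*$-homomorphism $x\otimes d\mapsto\lambda(x)d$, we get $\psi_2\in C^m(L_1\otimes D',M)$ with $\partial\psi_2=\id_{L_1}\otimes(f\circ q)$. Now average over independent Haar unitaries $u_0,\dots,u_m$ of $L_1$:
\[
\psi_3(b_1,\dots,b_m)=\int u_0^*\,\psi_2(u_0b_1u_1^*,\dots,u_{m-1}b_mu_m^*)\,u_m\,du_0\cdots du_m .
\]
This operation is contractive, commutes with $\partial$, and fixes $\id_{L_1}\otimes(f\circ q)$. By invariance of Haar measure, elements of $L_1$ can be moved between adjacent arguments of $\psi_3$ and pulled out at either end. Hence $\psi_3=\id_{L_1}\otimes\psi_4$ for some $\psi_4\in C^m(D',M')$. We have
\[
\partial\psi_4=f\circ q,\qquad\norm{\id_{L_1}\otimes\psi_4}\leq2^{n-1}\norm\psi .
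\]
Since $L_1\subset M_{\leq j}$, the cochain $\psi_4$ maps $C^*(D_2,\dots,D_j)$ into $L_2\otimes\dots\otimes L_j$.

For $j\geq2$, lift $e^{is_j}$ along $q\otimes\id$ to a unitary $V_j\in D_j\otimes L_j$. These unitaries commute. With $V=V_2\cdots V_N$, define a $*$-homomorphism $\gamma:M'\to D'\otimes M'$ by $\gamma(x)=V(1\otimes x)V^*$. It maps $L_2\otimes\dots\otimes L_j$ into $C^*(D_2,\dots,D_j)\otimes M'$, and $(q\otimes\id)\gamma(x)=x\otimes1$. It follows that
\[
g(x_1,\dots,x_m)=(\id\otimes\tau)\big((\psi_4\otimes\id_{M'})(\gamma(x_1),\dots,\gamma(x_m))\big)
\]
is adapted and satisfies $\partial g=f$. Finally, $\norm{g^{(l)}}\leq\norm{\id_{\MM_l\otimes M'}\otimes\psi_4}\leq2^{n-1}\norm\psi$.
\end{proof}

Together with Theorem \ref{thm:gamma}, these lemmas give our main result.

\begin{theorem}\label{thm:main}
Let $A$ be a separable \Cs-algebra of infinite depth, and let $n\geq2$. There is a cocycle in the cb-norm closure of $\partial C^{n-1}_\cb(A,A)$ which has no primitive in $C^{n-1}(A,A)$. In particular, $H^n(A,A)$ and $H^n_\cb(A,A)$ are infinite dimensional and not Hausdorff, and the natural map from the second to the first is non-zero.
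\end{theorem}
\begin{proof}
Let $Z$ be that closure, and suppose that each $\phi\in Z$ has a bounded primitive. Apply the open mapping theorem to the projection onto $Z$ of the Banach space
\[
\{(\phi,\psi)\in Z\oplus C^{n-1}(A,A)\mid\partial\psi=\phi\}.
\]
It gives a constant $c$ such that each $\phi\in Z$ has a primitive $\psi$ with $\norm\psi\leq c\norm\phi_\cb$.

Let $M'$ be any filtered matrix algebra, and $f\in C^n_\ad(M')$ a cocycle with $\norm f_\cb\leq1$. Given $l$, carry out the above construction for $M=L_1\otimes M'$, where the single factor $L_1$ is isomorphic to $\MM_l\otimes M'$. By Corollary \ref{cor:last} and Lemma \ref{lem:values}, $T\hat f$ belongs to $Z$, and its cb-norm is at most $1$. Lemma \ref{lem:descent} then gives an adapted primitive $g_l$ of $f$ with $\norm{g_l^{(l)}}\leq2^{n-1}c$.

A cluster point of $(g_l)$ in the finite dimensional space $C^{n-1}(M',M')$ is an adapted primitive of $f$ of cb-norm at most $2^{n-1}c$. By Lemma \ref{lem:normalize} we conclude that $\Gamma_n\leq(2n+2)^{n-1}c$, contrary to Theorem \ref{thm:gamma}.

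Thus the coboundaries are not closed in either complex. They have infinite codimension in the cocycles, since a bounded operator between Banach spaces whose range has finite codimension has closed range.
\end{proof}

\section{Examples}

\subsection{An AF-algebra of type I}
Let $\mathcal E$ be the unitization of the $c_0$-direct sum $\bigoplus_{m,k\geq1}\MM_m$, in which every matrix algebra occurs infinitely often. Its irreducible representations are the coordinate representations and the character $\chi$ at infinity. Let $\mathcal A$ be the unitization of the $c_0$-direct sum $\bigoplus_{N\geq1}\mathcal E^{\otimes N}$. This is a unital AF-algebra with countably many irreducible representations up to equivalence, all of them finite dimensional.

\begin{theorem}\label{thm:af}
The algebra $\mathcal A$ has infinite depth. Hence $H^n(\mathcal A,\mathcal A)\neq0$ and $H^n_\cb(\mathcal A,\mathcal A)\neq0$ for every $n\geq2$.
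\end{theorem}
\begin{proof}
Given $N$, let $Y_j$ consist of the representations $\sigma_1\otimes\dots\otimes\sigma_j\otimes\chi\otimes\dots\otimes\chi$ of the summand $\mathcal E^{\otimes N}$, where the $\sigma_i$ are coordinate representations. Given $\pi\in Y_{j-1}$, a unit vector $\zeta$ and $m$, replace the $j$-th tensor factor of $\pi$ by the $(m,k)$-th coordinate representation. The resulting representations $\pi_k$, with $v_k\eta=\zeta\otimes\eta$, satisfy \eqref{eq:prec}. This is condition (a). For (b), note that $I_j$ contains every tensor with the unit of a matrix summand in position $j$ and $1$ elsewhere.
\end{proof}

\subsection{Antiliminal quotients}
Let $A$ be separable, and denote by $\mathcal P(A)$ the set of primitive ideals $P$ such that $A/P$ is antiliminal. For each such $P$ fix an irreducible representation $\pi_P$ with kernel $P$. Then $\pi_P(\tilde A)$ contains no non-zero compact operator.

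\begin{lemma}\label{lem:glimm}
Let $X\subset\mathcal P(A)$, and let $\pi$ be an irreducible representation vanishing on $\bigcap_{P\in X}P$. Then $\pi\prec\{\pi_P\mid P\in X\}$.
\end{lemma}
\begin{proof}
Every vector state of $\pi$ is a weak$^*$ limit of vector states $\omega$ of representations $\pi_P$ with $P\in X$ \cite[\S3.4]{dix}. By Glimm's lemma in its matrix form \cite[Section 1.7]{bo}, a unital completely positive map into $\MM_m$ which vanishes on the compact operators is a pointwise limit of compressions by isometries. Apply this to $\omega(\,\cdot\,)1_m$ on $\pi_P(\tilde A)$, and pass to a diagonal sequence.
\end{proof}

\begin{theorem}\label{thm:prim}
Let $A$ be a separable \Cs-algebra. If $\mathcal P(A)$ is uncountable, or contains arbitrarily long chains, then $A$ has infinite depth. Hence $H^n(A,A)\neq0$ and $H^n_\cb(A,A)\neq0$ for every $n\geq2$.
\end{theorem}
\begin{proof}
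Given a chain $P_0\supsetneq\dots\supsetneq P_N$, the sets $Y_j=\{\pi_{P_j}\}$ satisfy Definition \ref{def:depth} by Lemma \ref{lem:glimm}.

Assume now that the lengths of chains are bounded and that $\mathcal P(A)$ is uncountable. Then $\mathcal P(A)$ is a finite union of antichains, and one of them is uncountable. Give it the weakest topology in which all the functions $P\mapsto\norm{a+P}$ are continuous. This topology is separable and metrizable, so the antichain has a non-empty countable subspace without isolated points. By Sierpi\'nski's theorem this subspace is homeomorphic to the set of finitely supported sequences in $\{0,1\}^\IN$. Let $X_j$ correspond to the sequences with exactly $j$ ones, and put $Y_j=\{\pi_P\mid P\in X_j\}$. Every point of $X_{j-1}$ is a limit of points of $X_j$, so (a) follows from Lemma \ref{lem:glimm}.

For (b), let $Q\in X_j$. The set $K=X_0\cup\dots\cup X_{j-1}$ is compact, and $Q$ contains none of its members. For $P\in K$ choose a positive $a\in P\setminus Q$ and $0<\eps<\norm{a+Q}$. The ideal generated by $(a-\eps)_+$ is not contained in $Q$, but is contained in every ideal from a neighbourhood of $P$. Cover $K$ by finitely many such neighbourhoods. The intersection of the corresponding ideals lies in $I_j$, and it is not contained in $Q$ because $Q$ is prime.
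\end{proof}

\begin{example}
Let $X$ be an uncountable compact metrizable space, and $B$ a separable \Cs-algebra which is not of type I. By Glimm's theorem $\mathcal P(B)$ is non-empty, so $\mathcal P(C(X)\otimes B)$ is uncountable. Thus $C(X)\otimes B$ has non-zero cohomology in all degrees $n\geq2$. Nuclear examples include $C([0,1])\otimes\mathcal O_2$, $C([0,1])\otimes\mathcal Z$, and the AF-algebra of continuous functions from the Cantor set to the CAR algebra.
\end{example}

\begin{example}
The \Cs-algebra of the discrete Heisenberg group has every irrational rotation algebra as a simple quotient. The kernels are distinguished by the image of the central generator, so Theorem \ref{thm:prim} applies. It also applies to the full \Cs-algebra of every countable group which maps onto the Heisenberg group. This includes non-abelian free groups and fundamental groups of closed orientable surfaces of genus at least two.
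\end{example}

\section{Perturbation Results}

Vanishing of $H^2$ and $H^3$ is only a sufficient condition for stability under perturbations, so Theorem \ref{thm:af} does not by itself decide whether $\mathcal A$ is stable. In this section we show that it is not. The new products are deformations in the sense of Rieffel \cite{rie}, with the Hilbert matrix as the deformation parameter.

\begin{theorem}\label{thm:unstable}
There are associative products $\times_N$ on $\mathcal A$, converging to the original product in cb-norm as $N\to\infty$, with the following properties.
\begin{enumerate}[{\rm(i)}]
\item With the original involution, $(\mathcal A,\times_N)$ is $*$-isomorphic to a \Cs-algebra.
\item Every algebra isomorphism $S:(\mathcal A,\times_N)\to\mathcal A$ satisfies $\norm{S-\id}\geq1/\sqrt2$.
\end{enumerate}
\end{theorem}
\begin{proof}
Index the matrix units of $\MM_2$ by $\{0,1\}$. Let $z\in\mathcal E^{**}$ be the sum of the projections $e_{11}$ in all the summands $\MM_2$ of $\mathcal E$. Then $\delta(a)=za-az$ is a derivation of $\mathcal E$ with $\delta^3=\delta$ and $\norm\delta_\cb\leq1$. Fix $N\geq2$, and let $\delta_j$ be the copy of $\delta$ acting on the $j$-th factor of $\mathcal E^{\otimes N}$. The joint eigenspaces of the $\delta_j$ grade this algebra, with degrees in $\{-1,0,1\}^N$.

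Let $\theta_{jk}=\eps_N/(N(k-j))$ for $j\neq k$, and $\theta_{jj}=0$, where $\eps_N>0$ is determined by
\begin{equation}\label{eq:pi}
\sum_{j<k,\ k-j\text{ odd}}\theta_{jk}=\pi .
\end{equation}
The left-hand side equals $\eps_N\sum_m(1/m-1/N)$, summed over odd $m<N$. So $\eps_N\to0$. Write $\theta(p,p')=\sum_{j,k}\theta_{jk}p_jp'_k$. For $a,b\in\mathcal E^{\otimes N}$ of degrees $p$ and $p'$ put
\[
a\times_Nb=e^{i\theta(p,p')}ab .
\]
We keep the original product on the complementary direct summand of $\mathcal A$. For arbitrary $a,b\in\mathcal E^{\otimes N}$,
\[
a\times_Nb=\sum_{r\geq0}\frac{i^r}{r!}\sum\theta_{j_1k_1}\cdots\theta_{j_rk_r}\,\delta_{j_1}\cdots\delta_{j_r}(a)\,\delta_{k_1}\cdots\delta_{k_r}(b).
\]
The inner sum is the product of a row of length $N^r$, the matrix $\theta^{\otimes r}$, and a column of length $N^r$. Hilbert's inequality gives $\norm\theta\leq\pi\eps_N/N$. Hence $\times_N$ is within $e^{\pi\eps_N}-1$ of the original product in cb-norm.

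Let $P_s$, for $s\in\{0,1\}^N$, be the joint spectral projections of the $N$ copies of $z$. The map $a\mapsto\sum_{s,t}e^{i\theta(s,t)}P_saP_t$ is a $*$-homomorphism from $(\mathcal E^{\otimes N},\times_N)$ into $(\mathcal E^{\otimes N})^{**}$, and it is bounded below. This proves (i).

For (ii), suppose that $c=\norm{S-\id}<1/\sqrt2$. Consider the filtered matrix algebra $M=\MM_2^{\otimes N}$, with matrix units $e_{st}$ for $s,t\in\{0,1\}^N$. It carries the deformed product $e_{st}\times_Ne_{tr}=e^{i\theta(s-t,t-r)}e_{sr}$. For $y\in\IN^N$, select the $y_j$-th copy of $\MM_2$ in the $j$-th factor of $\mathcal E^{\otimes N}$. This gives a central projection $p_y\in\mathcal A$ and a representation $\pi_y:\mathcal A\to p_y\mathcal A\cong M$. As $p_y$ has degree zero, $S(p_y)$ is a central idempotent. Its distance to $p_y$ is less than $1$, so it equals $p_y$. Thus $\pi_yS=S_y\pi_y$ for an isomorphism $S_y:(M,\times_N)\to M$ with $\norm{S_y-\id}\leq c$. The limit $S_\infty=\Lim_yS_y$ is again such an isomorphism.

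We claim that $S_\infty$ preserves each $M_{\leq j}$. Given $x\in M_{\leq j}$ and $y_1,\dots,y_j$, there is $a\in\mathcal A$ with $\pi_y(a)=x$ for all $y_{j+1},\dots,y_N$. For every $b\in\mathcal A$, the iterated limit of $\pi_y(b)$ in these last variables belongs to $M_{\leq j}$. Taking $b=S(a)$ proves the claim.

We compare $S_\infty$ with an explicit isomorphism. Put $F(s)=\sum_{j<k}\theta_{jk}s_js_k$ and
\[
\beta(s,t)=\theta(s,t)-F(s)+F(t)=\sum_{j<k}\theta_{jk}(s_j+t_j)(t_k-s_k).
\]
The first expression shows that $S_0(e_{st})=e^{i\beta(s,t)}e_{st}$ defines an isomorphism $(M,\times_N)\to M$. The second shows that $S_0$ preserves each $M_{\leq j}$. So the automorphism $S_\infty S_0^{-1}$ of $M$ preserves each $M_{\leq j}$, and hence each relative commutant $M_{\leq j}\cap(M_{\leq j-1})'$. It is therefore a tensor product of automorphisms of $\MM_2$. Consequently, the coefficient of $e_{s0}$ in $S_\infty(e_{s0})$ has the form
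\[
\lambda(s)=e^{-iF(s)}\prod_j\lambda_j(s_j).
\]
Since $|\lambda(s)-1|\leq c$, each $\lambda(s)$ is non-zero and has argument in $(-\pi/4,\pi/4)$. Let $s'$ and $s''$ be the indicator functions of the odd and of the even indices. By \eqref{eq:pi},
\[
\frac{\lambda(s'+s'')\,\lambda(0)}{\lambda(s')\,\lambda(s'')}=e^{-i(F(s'+s'')-F(s')-F(s''))}=-1 .
\]
The left-hand side has argument in $(-\pi,\pi)$, and this contradiction proves (ii).
\end{proof}

By \cite[Theorem A]{rr}, a \Cs-algebra sufficiently close to a separable nuclear one in the completely bounded Banach--Mazur distance is isomorphic to it. For von Neumann algebras, a small completely bounded perturbation of the product is moreover undone by an isomorphism close to the identity \cite[Proposition 3.2]{rr}. Theorem \ref{thm:unstable} shows that this stronger conclusion does not extend to separable nuclear \Cs-algebras, even to AF-algebras of type I.

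\end{document}
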